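\documentclass[12pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\bH}{\mathbf H}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[The conjectures on simply connected manifolds]
{The Greenfield-Wallach and Katok conjectures fail on a simply connected manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

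A smooth vector field $X$ on a closed connected manifold $M$ is \emph{cohomology-free (CF)} if for every $f\in C^\infty(M)$ there are $u\in C^\infty(M)$ and a constant $c$ such that
\[
Xu=f-c .
\]
A diffeomorphism $\phi$ is (CF) if the same holds for the equation $u\circ\phi-u=f-c$. Diophantine linear flows and translations of tori have this property. Katok \cite{Hu}, \cite{Kat} conjectured that there are no other examples, up to smooth conjugacy. For diffeomorphisms the question goes back to Herman \cite{He}.

Greenfield and Wallach \cite{GW} had made the same conjecture for \emph{globally hypoelliptic (GH)} vector fields, those for which a distribution $U$ is smooth whenever $XU$ is. Forni \cite[\S 3]{Fo}, following Chen and Chi \cite{CC}, showed that (CF) and (GH) are equivalent.

The conjectures hold in dimension two \cite{GW}, in dimension three \cite{Fo}, \cite{Ko}, \cite{Ma}, and for homogeneous flows \cite{FFH}. F. and J. Rodriguez Hertz \cite{HH} proved that a (CF) flow fibers over a Diophantine flow on a torus of dimension equal to the first Betti number. This gives no information when that number is zero, which is also the hard case in dimension three: there the proof relies on Taubes' theorem \cite{Ta}. Avila, Fayad and Kocsard \cite{AFK} found diffeomorphisms of manifolds other than tori with only one invariant distribution, but Karaliolios \cite{Kar} showed that constructions of that kind should not be expected to give (CF) systems. We prove:

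\begin{theorem}\label{main}
On the compact simply connected Lie group $M=SU(2)^{30}$ there is a volume-preserving $C^\infty$ vector field which is (CF) and (GH), and whose time-one map is a (CF) diffeomorphism.
\end{theorem}

Thus the conjectures are false, for flows and for diffeomorphisms. They cannot be repaired by admitting extensions of Diophantine systems, because the example has no toral factor. Indeed a continuous eigenfunction of a minimal system on a simply connected manifold is constant.

The vector field is conjugate, for every $n$ and up to a very small error, to a small multiple of a field $X^{(n)}$ close in structure to a periodic flow. The conjugacies grow polynomially with the time scale. Write $M=Z\times C$, with two equal halves. At level $n$ the periodic flow turns most factors of $Z$, which serve as clocks. The factors of $C$ are multiplied, on the left or on the right, by Haar distributed functions of high harmonics of the clocks. This removes the slow spectrum of every function with zero mean over $C$. Left and right multiplications commute, so the dynamics of the next level can be written on one side while the other side averages. Functions on $Z$ survive, but they keep zero mean over $Z$. At the next level the halves are exchanged, and these functions are removed as well.

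Some ingredients have well-known ancestors. Successive conjugations are due to Anosov and Katok \cite{AK}, and equidistributing loops are used in \cite{FH} and \cite{AFK}. The factorization into commutators in Lemma \ref{circuit} is that of the Solovay-Kitaev algorithm \cite{DN}. Prescribing the renormalization of a map by a small perturbation is the theme of \cite{BGH}. Lemma \ref{averaging} is a variant of the classical averaging method.

In \S\ref{s2} and \S\ref{s3} we reduce Theorem \ref{main} to Proposition \ref{prop}. The tools are collected in \S\ref{s4}. The conjugacies are built in \S\ref{s5}, and their effect on functions is computed in \S\ref{s6}.

\section{Cohomology-free vector fields}\label{s2}

For a volume-preserving flow $\phi_t$, let $\nu_f$ be the spectral measure of $f$, so that $\langle f\circ\phi_t,f\rangle=\int e^{it\lambda}\,d\nu_f(\lambda)$.

\begin{lemma}\label{criterion}
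Let $X$ generate a smooth volume-preserving flow $\phi_t$. Assume that
\begin{enumerate}
\item[(a)] for every $s$, the $C^s$ norm of $\phi_t$ grows at most polynomially in $t$;
\item[(b)] $\nu_f\{\lambda:\operatorname{dist}(\lambda,2\pi\Z)\le\varepsilon\}=O(\varepsilon^\infty)$ for every smooth $f$ of mean zero.
\end{enumerate}
Then $\phi_1$ and $X$ are (CF).
\end{lemma}

\begin{proof}
Let $\eta$ be a cutoff equal to $1$ near $0$ and supported in $(-1,1)$. Define smooth $2\pi$-periodic functions by the following formulas on $[-\pi,\pi]$:
\[
m_{-1}=\frac{1-\eta(\lambda)}{e^{i\lambda}-1},\qquad
m_k=\frac{\eta(2^k\lambda)-\eta(2^{k+1}\lambda)}{e^{i\lambda}-1}\quad(k\ge0).
\]
Put $u_k=\sum_l\hat m_k(l)\,f\circ\phi_l$. By (b), $\|u_k\|_{L^2}$ decays faster than any power of $2^{-k}$. Since $|\hat m_k(l)|\le C_j(1+2^{-k}|l|)^{-j}$ for all $j$, by (a) each Sobolev norm of $u_k$ is at most a power of $2^k$. By interpolation, $u=\sum u_k$ converges in $C^\infty$. It solves $u\circ\phi_1-u=f$, and hence $X\int_0^1u\circ\phi_t\,dt=f$.
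\end{proof}

\section{Renormalization}\label{s3}

\subsection{The periodic flows}
Let $G=SU(2)$ be the group of unit quaternions $g=\zeta_1+\zeta_2\qj$, and put $\varphi_k=\arg\zeta_k$. The \emph{Hopf flow} is $g\mapsto e^{\qi t}g$. For $e$ in the Lie algebra we call $g\mapsto eg$ a \emph{left field} and $g\mapsto ge$ a \emph{right field}. Right fields commute with the Hopf flow.

Let $p=13$ and $M=Z\times C$, where both halves are $G^{p+2}$, with coordinates
\[
(x_1,\dots,x_p,u_1,u_2)\in Z,\qquad (y_1,\dots,y_p,u_3,u_4)\in C .
\]
The $x_i$ are \emph{clocks}. The other factors are \emph{registers}, and the four registers $u_i$ are \emph{relays}. We write $\E_A$ for the mean over a factor, or a set of factors, $A$.

Let $b_1=2$, $a_n=b_n^q$ and $b_{n+1}=a_n^{100p}$, where $q$ is a large integer fixed in \S\ref{hidden}. All objects below are sequences indexed by the \emph{level} $n$. We usually drop the index, and a prime refers to level $n+1$. Let $E_i$ generate the Hopf flow on $x_i$, and put
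\[
\omega_i=a^{1-i},\qquad X_0=\sum_{i=1}^p\omega_iE_i .
\]
This flow is periodic. A tensor has \emph{weight} $v\in\Z$ if its Lie derivative along $X_0$ is $iv\omega_p$ times itself.

Fix smooth functions $\rho_1,\rho_2$ of $|\zeta_1|^2$ with $\rho_1^2+\rho_2^2=1$ and $\rho_k=0$ where $|\zeta_k|\le1/3$. The map $m(g)=\rho_1e^{\qi a\varphi_1}+\rho_2e^{\qi a\varphi_2}\qj$ of $G$ satisfies $m(e^{\qi t}g)=e^{\qi at}m(g)$. Define
\begin{gather*}
\cR(x,u_1,u_2;\,y,u_3,u_4)=(y,u_3,u_4;\,\hat x,u_1,u_2),\\
\hat x_i=m(x_{i+1})^{-1}x_i\quad(i<p),\qquad \hat x_p=y_1^{-1}x_p .
\end{gather*}
This diffeomorphism takes each slice $Z\times\{pt\}$ to a slice $\{pt\}\times C$ and preserves its volume. Moreover
\begin{equation}\label{X1}
X_1:=\omega_p\cR^*X_0'=X_0+Y,
\end{equation}
where $Y$ turns each $y_i$ along the Hopf flow with speed $\omega_p\omega_i'$.

\subsection{Orders and scales}
A sequence of smooth functions or tensors has \emph{order} $r\in\R$ if each of its $C^s$ norms is at most $a^{-r+o(1)}$ as $n\to\infty$. It is \emph{slow} if it has order $0$, and \emph{negligible} if it has every order. We write $\equiv$ for equality up to a negligible term. A function or map has \emph{scale} $\Lambda$ if each $C^s$ norm is at most $\Lambda^sa^{o(1)}$. Scales multiply under composition. Since $a'$ is a fixed power of $a$, the words slow and negligible mean the same at consecutive levels.

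We use the diagonal argument, in which a parameter tends to its limit sufficiently slowly with $n$, in three forms.
\begin{itemize}
\item A series whose terms have orders tending to infinity has an asymptotic sum, which is a finite partial sum at each level.
\item A function of order $r$ agrees, up to a negligible term, with its Fourier expansion truncated at a frequency $a^{o(1)}$.
\item Suppose that for every $\eta>0$ a construction has negligible error and loses a factor $a^{C_s\eta}$ in $C^s$. Then it can be done with negligible error and loss $a^{o(1)}$.
\end{itemize}
At finitely many levels all choices may be arbitrary.

A function is \emph{fast} if, up to a negligible term, it has scale $a^2$ and all its weights are at distance at least $a^4$ from $a^{p-5}\Z$.

\begin{proposition}\label{prop}
There are slow divergence-free fields $X^{(n)}$ and volume-preserving diffeomorphisms $H=H_n$, with $H^{\pm1}$ of scale $a^{10}$, which have the following properties. Put $V=\omega_p\cR^*X^{(n+1)}-X_0$.
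\begin{enumerate}
\item $H_*(X_0+V)\equiv X^{(n)}$, and $V/\omega_p$ has scale $a$.
\item If $f$ has scale $b$ and $\E_Cf=0$, then $f\circ H$ is fast.
\item If $f$ has scale $b$ and mean zero, then $\E_Z(f\circ H)\equiv0$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\Omega_1=2\pi$, $\Omega_{n+1}=\Omega_na_n^{1-p}$ and
\[
\bH_n=H_1\cR_1^{-1}\cdots H_n\cR_n^{-1}.
\]
The maps $\cR^{\pm1}$ have scale $a^p$, so $\bH_n^{\pm1}$ has scale $a_n^{p+11}\le b_{n+1}$. By (1), consecutive terms of the sequence $(\bH_{n-1})_*(\Omega_nX^{(n)})$ differ by a negligible field. The sequence therefore converges in $C^\infty$ to a divergence-free field $X$, and
\[
\bH_{n-1}^*X\equiv\Omega_nX^{(n)},\qquad (\bH_{n-1}H_n)^*X\equiv\Omega_n(X_0+V).
\]
We check the hypotheses of Lemma \ref{criterion}.

For fixed $s$ and large $n$, the $C^s$ norm of $\bH_{n-1}^*X$ is at most $\Omega_n^{1/2}$. Its flow is then bounded in $C^s$ for $|t|\le\Omega_n^{-1/2}$. For the least $n$ satisfying this inequality, $a_n$ is at most a fixed power of $|t|$. This gives (a).

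Let $f$ be a fixed smooth function of mean zero. Then $f\circ\bH_{n-2}$ has scale $b_{n-1}$. By (3) at level $n-1$, the function $f\circ\bH_{n-1}$ has negligible mean over $C$. It has scale $b_n$, so by (2) the function $g=f\circ\bH_{n-1}\circ H_n$ is fast.

Let $l\in\Z$. On weight $v$ the operator $\Omega_nX_0-2\pi il$ is multiplication by $i\Omega_{n+1}(v-2\pi l/\Omega_{n+1})$, and $2\pi/\Omega_{n+1}$ is a multiple of $a^{p-1}$. On weights at distance at least $a^4/2$ from $a^{p-5}\Z$, its inverse therefore has norm at most $2\Omega_{n+1}^{-1}a^{-4}$ in every Sobolev space.

On functions of scale $a^2$ the operator $\Omega_nV$ costs a factor $\Omega_{n+1}a^{2+o(1)}$. It changes weights by at most $a$, up to a negligible term. Indeed $V$ is slow in the coordinates $(y,u,\hat x_1,\dots,\hat x_{p-1},x_p)$, and in these coordinates $X_0/\omega_p$ is the Hopf flow on $x_p$.

A truncated Neumann series, applied $k$ times, now gives the following. For all $k$ and $j$ and for large $n$,
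\[
f=(X-2\pi il)^ku+O(a_n^{-j})\ \text{ in }L^2,\qquad \|u\|_{L^2}\le\Omega_{n+1}^{-k},
\]
uniformly for $|l|$ less than any given power of $a_n$. Hence
\[
\nu_f([2\pi l-\varepsilon,2\pi l+\varepsilon])^{1/2}\le(\varepsilon/\Omega_{n+1})^k+O(a_n^{-j}).
\]
Take the largest $n$ with $\Omega_{n+1}\ge\sqrt\varepsilon$. Then $a_n$ is at least a fixed positive power of $1/\varepsilon$. Sum over $|l|\le1/\varepsilon$. The remaining $l$ contribute $O(\varepsilon^\infty)$ because $f$ is smooth. This gives (b). Finally, (CF) vector fields are (GH) by \cite[\S 3]{Fo}.
\end{proof}

\section{Windows, phases and shears}\label{s4}

\subsection{Windows}
A \emph{window} is an open subset of $G$ which meets every Hopf circle. Every window contains finitely many disjoint closed flow boxes whose interiors form a window. To see this, cover the base $S^2$ by very small discs, each meeting a bounded number of the others. Over them choose nearly horizontal sections inside the window, one after another, each avoiding the previous ones.

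Cutting the boxes in the flow direction gives any number of disjoint subwindows. Their cutoffs are slow if that number is $a^{o(1)}$. Each window contains the support of a \emph{density}, a smooth function with mean $1$ on every Hopf circle. It also contains the support of a \emph{depth function} $G\to[0,1]$, equal to $1$ on a subwindow called the \emph{core}.

\subsection{A Haar distributed map}
\begin{lemma}\label{haar}
There is a smooth homotopy $\Phi_s:\T^5\to G$, $0\le s\le1$, such that $\Phi_0=1$ and $\Phi_1$ carries Lebesgue measure to Haar measure.
\end{lemma}

\begin{proof}
Under Haar measure, $|\zeta_1|^2$ is uniform on $[0,1]$, and $\varphi_1,\varphi_2$ are uniform and independent of it and of each other. It suffices to find a null-homotopic map $w=w_1+w_2\qj:\T^3\to G$ for which $F=|w_1|^2$ is uniform. We then take $\Phi_1=e^{\qi t}we^{\qi t'}$.

Start from a null-homotopic $w$ which meets both circles $\zeta_k=0$ and is transverse to them. By rescaling $w_1$ and $w_2$ we can modify $F$ freely in $\{0<F<1\}$, as long as its values stay in $(0,1)$. Make it a Morse function there.

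Each critical level $F=c$ separates $\T^3$, so it contains regular points. Near four of them insert pairs of critical points \cite[Lemma 8.2]{Mi}: pairs of indices $(0,1)$ and $(2,3)$ with values $(c-\delta,c)$, and pairs of the same indices with values $(c,c+\delta)$. Here $\delta$ is small. On every critical level, index $i$ now occurs if and only if index $i+2$ does, for $i=0,1$.

Choose a smooth positive probability density $\mu$ which is constant in a Morse chart at each critical point. Choose the constants so that on each level they have the same sum for indices $i$ and $i+2$. A point of index $i$ and value $c$ contributes to $\int e^{\sqrt{-1}\,tF}d\mu$ its constant times
\[
(\pi/t)^{3/2}\exp\big(\sqrt{-1}\,(tc+\pi(3-2i)/4)\big),
\]
up to $O(t^{-\infty})$. These contributions cancel, so $F_*\mu$ has a smooth density on $(0,1)$. The density is positive, because every level has regular points.

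Near $F=0$ the map $w_1$ is a submersion to $\C$. The density of $F_*\mu$ is then the angular mean of a smooth positive function, so it is smooth and positive up to $0$. The same holds at $1$. Compose $F$ with its distribution function, a diffeomorphism of $[0,1]$, and rescale $w_1,w_2$ accordingly. Finally, by Moser's theorem \cite{Mo}, a diffeomorphism of $\T^3$ carries Lebesgue measure to $\mu$.
\end{proof}

\subsection{Hidden phases}\label{hidden}
Put $B=b^6$ and $L=10(p+4)$. The \emph{hidden phases} are the following functions with values in $\R/2\pi\Z$, where $k=1,2$:
\begin{align*}
\theta_{i,k}&=a\varphi_k(x_i), && 2\le i\le p,\\
\sigma_{i,k,l}&=B^l\varphi_k(x_i), && 6\le i\le9,\ 1\le l\le L,\\
\lambda_l&=b^{3l\,d(x_3)}, && 1\le l\le N .
\end{align*}
The function $d:G\to[-1,1]$ and the integer $N$ are chosen in \S\ref{ramps}, independently of $q$. Fix $q$ so that $B^{L+1}$ and $b^{3N+4}$ are at most $a^{1/2}$. A phase is \emph{even} or \emph{odd} according to the index of its clock.

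A function on $M$ has a given order or scale \emph{in the hidden phases} if it arises, by substituting these phases, from a function of that order or scale on $M$ times a torus. We require the latter to be independent of $\theta_{i,k}$ and $\sigma_{i,k,l}$ where $|\zeta_k(x_i)|$ is below a fixed positive threshold. Let $\cS_r$ denote the functions of order $r$ in the phases $\theta$ alone, with threshold $1/4$. Tensors are expanded in right fields.

Differentiation along a right field maps $\cS_r$ to $\cS_{r-1}$ for a clock, and to $\cS_r$ for a register. Let $T_i$ generate the circle action which turns $x_i$ along the Hopf flow and adds the same angle to $\theta_{i+1,1}$ and $\theta_{i+1,2}$. These actions commute with the right fields, and $X_0$ acts on $\cS_r$ as $\sum\omega_iT_i$.

The pull-back of a slow function by $\cR$ lies in $\cS_0$. In right fields, the Jacobian of $x\mapsto\hat x$ is triangular, with identity diagonal and entries in $\cS_{-1}$. Hence the pull-back by $\cR$ of a right field on some $y_i$ is tangent to $Z$, with coefficients in $\cS_{-p}$.

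\subsection{Circuits}
A \emph{left shear} of a register $A$ multiplies it on the left by a function of the other factors. Right shears, and the corresponding \emph{shear fields}, are defined likewise. Put
\[
X_\flat=X_0-\sum_{i=6}^9\omega_iE_i .
\]
The next lemma removes the hidden phases from a shear field.

\begin{lemma}\label{circuit}
Let $P$ be a left shear field of a register $A$. Assume that it is $T_1$-invariant, has order $3/2$ in the hidden phases, and is supported in $\{x_4\in S\}$. Let $S'$ be a neighbourhood of $S$ of width at least $a^{-o(1)}$. There is a left shear $\Gamma$ of $A$, trivial for $x_4\notin S'$, such that
\[
\Gamma_*(X_\flat+P)=X_\flat+P^\sharp,
\]
where $P^\sharp$ is a slow left shear field on $M$. Moreover:
\begin{enumerate}
\item[(a)] If $P$ involves no hidden phases other than the $\sigma$'s, then $P^\sharp$ has order $1/2$.
\item[(b)] On each piece of a slow partition of unity in $x_2$ we have $\Gamma=\exp(\vartheta e)\tilde\Gamma$. Here $e$ is a constant unit vector, and $\vartheta$ is a real function of the clocks, of order $-1$, which is independent of $x_6,x_8$ or of $x_7,x_9$. The factor $\tilde\Gamma$ is slow in the hidden phases, and involves only those registers and phases $\sigma$ which occur in $P$.
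\item[(c)] For $x_2$ in a fixed window $O_2$, the shear $\Gamma$ is the holonomy of $P$ along $X_\flat$ for the time $\psi(x_2)$, where $\psi/a$ is a fixed function.
\end{enumerate}
The same holds for right shears.
\end{lemma}

\begin{proof}
Choose disjoint flow boxes for $x_2$, a density $\chi$ supported in their interiors, and a window $O_2$ disjoint from them. Solve $X_\flat\psi=\chi-1$.

For times $O(a)$, the flow of $X_\flat$ acts through $T_1$, which $P$ does not see, and through slow displacements of the other variables. So the holonomy in (c) is slow in the hidden phases. It conjugates $X_\flat+P$ to $X_\flat+P_1$, where $P_1$ is $\chi$ times a translate of $P$ along the flow.

Fix a box, with time coordinate $\tau\in[0,1]$. Let $g_\tau$ be the holonomy of $P_1$ from the entrance of the box. We regard $g=g_1$ as an $X_\flat$-invariant function in the box. Then $g-1$ has order $1/2$ in the hidden phases.

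For a unit vector $e$, the rotation of $e^\perp$ by the angle $t$ is $R_e(t)=\Ad\exp(te/2)$. A \emph{gate} is a function $\exp\Xi$, where
\[
\Xi=R_e(m\cdot\Theta)v .
\]
Here $\Xi$ is $X_\flat$-invariant in the box, $\Theta$ is a list of hidden phases of one parity, $|m|\le a^{o(1)}$, and $v\in e^\perp$ is a function of positive order without hidden phases. We also require that each phase in $\Theta$ have a real determination near the support of $\Xi$.

We claim that $g$ is a product of $a^{o(1)}$ gates and a factor $\equiv1$. Suppose that $g=\exp F$ with $F$ of order $r>0$. On the entrance of the box, expand $F$ in the hidden phases and truncate. Cut the coefficients by a fixed partition of unity in $x_2,\dots,x_p$, so that real determinations exist. This writes $F$ as a sum of terms, each the product of a $T_1$-invariant harmonic in the even phases, a sine or cosine in the odd phases, and a vector of the standard basis $e_1,e_2,e_3$.

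Each basis vector is a bracket $[v,v']$ with $v\perp e_1$ and $v'\perp e_2$, and a linear oscillation is a sum of two circular ones. Therefore
\[
F\equiv\sum[\Xi,\Xi'],
\]
with $a^{o(1)}$ terms, $\Xi$ even, $\Xi'$ odd, and both of order $r/2$. The coefficient is put into $\Xi$, while $\Xi'$ carries a cutoff in the clocks $x_2,\dots,x_p$ equal to $1$ on the support of that coefficient. Both are $T_1$-invariant, so their $X_\flat$-invariant extensions to the box keep their order.

The product of the group commutators of $\exp\Xi$ and $\exp\Xi'$ equals $g$ up to order $3r/2$. It does not enlarge the support. Repeating this with the remaining factor, and using the diagonal argument, proves the claim.

Now give each gate its own interval of $\tau$, in the order of the product. Choose a real function $S_0$ of order $-1$ which equals $m\cdot\Theta$ modulo $2\pi$ on the support of $\Xi$. We take it to be a sum of functions of single clocks of the given parity, times a cutoff in $x_2,x_4$. On the interval use the path
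\[
\gamma=\exp(-\beta_1(\tau)S_0e/2)\,\exp(\beta_2(\tau)\Xi)\cdot(\text{previous gates}).
\]
First $\beta_1$ rises from $0$ to $1$, then $\beta_2$ does, and then $\beta_1$ returns to $0$. The generator of this path is
\[
(X_\flat\gamma)\gamma^{-1}=-X_\flat(\beta_1S_0)\,e/2+(X_\flat\beta_2)\,v .
\]
It contains no hidden phase. It is slow, because $x_2,\dots,x_p$ have speeds at most $1/a$. In case (a), $S_0$ has order $-1/2$, so the generator has order $1/2$.

Insert the last, negligible, factor on a final interval. Then $\gamma$ goes from $1$ to $g$. So the shear $\gamma g_\tau^{-1}$ is supported in the box, and it replaces $P_1$ there by the generator of $\gamma$. Its composition with the holonomy, over all the boxes, is $\Gamma$. Property (b) holds with $\vartheta=-\beta_1S_0/2$.
\end{proof}

\subsection{Averaging}
For divergence-free fields $W,W'$ put
\[
\dv(gW\wedge W')=(Wg)W'-(W'g)W+g[W,W'].
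\]
This is the divergence of bivectors. It commutes with volume-preserving maps. Every left or right field is a bracket of two fields of the same kind, so every shear field is the divergence of a bivector tangent to its register.

We use the following classes $\cV$ of vector fields, filtered by order.
\begin{itemize}
\item The left (or the right) shear fields of a given relay, with coefficients in $\cS_r$. Brackets add orders.
\item The classes $\cV^Z$ and $\cV^C$ of fields $\dv\beta$, where $\beta$ is a bivector tangent to $Z$, respectively $C$, with coefficients in $\cS_r$. The order is that of $\beta$. Since $[W,W']=\dv(W\wedge W')$, brackets add orders with a loss of at most $2$.
\end{itemize}
In each case we also require the coefficients to be supported over a given closed set of values of $x_4$ or of $y_4$. For $w\in\cV$ of order greater than $3$, the action of the time-one map $e^w$ on these classes is given by its Lie series, up to a negligible term. This follows from Taylor's formula, since $e^{tw}$ has scale $a$ for $|t|\le1$.

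Let $X_*$ be either $X_\flat$, with $k_*=3$, or $X_1$, with $k_*=4$. Write $\langle\cdot\rangle$ for the mean over $T_1,\dots,T_{k_*}$, taken before the phases are substituted.

\begin{lemma}\label{averaging}
Suppose that we are given a linear space of \emph{admissible} fields in $\cV$, and $c\ge0$, with the following property.
\begin{enumerate}
\item[$(*)$] For every $\Delta=\langle\Delta\rangle\in\cV$ of order $s$, there is an admissible $Q$ of order $s-c$ such that $\langle Q\rangle-\Delta$ has order $s+1$.
\end{enumerate}
Let $P\in\cV$ have order $r\ge2c+9$. Then there are an admissible $Q$ of order $r-c$, and $w\in\cV$ of order $r-c-3$, such that
\[
e^w_*(X_*+P)\equiv X_*+Q .
\]
If $P$ is changed by a term of order $s\ge r$, then a given solution can be corrected by terms of orders $s-c$ and $s-c-3$.
\end{lemma}

\begin{proof}
If $\Delta$ has order $s$ and $\langle\Delta\rangle=0$, then $[w,X_*]\equiv\Delta$ has a solution of order $s-3$. Indeed, the nonzero harmonics of size at most $a^{1/2}$ have divisors at least $\omega_{k_*}/2$, and the others are negligible. The rest of $X_*$ commutes with the $T_i$ and raises orders by $k_*$, so it is absorbed by a Neumann series.

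Suppose that $\Delta=e^w_*(X_*+P)-X_*-Q$ has order $s\ge r$. Use $(*)$ to choose a correction $\delta Q$ for $\langle\Delta\rangle$. Then choose $\delta w$, of order $s-c-3$, to cancel the part of $\Delta-\delta Q$ with mean zero. Every other new term of the Lie series contains $\delta w$ together with one of $P$, $w$, $\delta w$. Its order is at least $(s-c-3)+(r-c-3)-2\ge s+1$. So the error gains one order.

Start from $Q=w=0$, or from the given solution. Iterate and take asymptotic sums.
\end{proof}

\section{The conjugacies}\label{s5}

The clock $x_2$ runs the circuits, $x_3$ selects frequencies, and $x_4$ keeps the schedule. Unless stated otherwise, windows now refer to $x_4$.

\subsection{Masks}
Choose densities $\chi_R,\chi_L,\chi_Y$ supported in three disjoint windows, and solve $X_0\psi_\bullet=\chi_\bullet-1$. Attach $\chi_R$ to $x_6,x_7$, attach $\chi_L$ to $x_8,x_9$, and attach $\chi_Y$ to all the $y_i$. Let $D$ turn each of these factors along the Hopf flow by its speed in $X_1$ times the corresponding $\psi_\bullet$. Let $D_c$ be the part of $D$ which acts on the clocks. It is the time-one map of a field of order $2$.

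For the field $\tilde X=D_*X_1$, each of these factors moves only on the support of its density. Off the three supports, $\tilde X=X_\flat$. Also
\[
(D_c^{-1})_*\tilde X=X_0+\chi_YY .
\]

Let $\rho$ vanish on $[0,1/4]$ and equal $1$ on $[1/2,1]$. The \emph{right mask} of a register $A$, with switch $s\in[0,1]$, multiplies $A$ on the right by
\[
\prod_{i=6,7}\ \prod_{k=1,2}\Phi_{s\rho(|\zeta_k(x_i)|)}(\sigma_{i,k,l+1},\dots,\sigma_{i,k,l+5}).
\]
Different pairs $(A,k)$ use disjoint blocks $l+1,\dots,l+5$. The \emph{left mask} is defined in the same way with $i=8,9$, and acts on the left. A mask is \emph{on} if $s=1$ and \emph{off} if $s=0$.

Thus a mask which is on contains, at every point, a Haar distributed factor with even phases and another with odd phases. In the \emph{default state}, all right masks are on and all left masks are off.

\subsection{Programs}
A \emph{program} is a finite list of steps, assigned to a window with a depth function. The steps are performed in turn as the depth increases, on disjoint intervals of depth. They are therefore undone as the orbit leaves the window. In each step a function $\beta$ of the depth rises from $0$ to $1$. There are three kinds of steps.

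\begin{enumerate}
\item[(M)] One mask of one register is switched on or off, while its other mask is on. For $u_1$ and $u_2$ we also allow the other mask to be off. Each register of $C$ has a mask on at all times.
\item[(S)] A shear $\exp(\beta F)$ is applied to one register. Here $F$ is slow, is $X_\flat$-invariant in the window, and is independent of $x_1$. For $u_1$ and $u_2$ it is also independent of $C$. All masks on the side of the shear are off, and all masks on the other side are on.
\item[(C)] A clock is moved by $\exp\dv(\beta\mathsf B)$. Here $\mathsf B$ is a bivector of order $5$ tangent to that clock, is $X_\flat$-invariant in the window, and depends only on the clocks and $u_1,u_2$. The masks of $u_1,u_2$ are off, and so are all masks which depend on the moved clock.
\end{enumerate}
When $x_1$ is moved, we keep $x_1y_p$ fixed rather than $y_p$, and we require the left masks to be off. Steps (M) allow us to reach whatever state a step (S) or (C) requires.

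Let $\Pi$ be the composition of the maps in steps (S) and (C), with later steps on the outside. Let $\cM$ be the product of all masks, with their switches as functions of $x_4$. Outside the programs, $\Pi$ is the identity and $\cM$ is in the default state.

A completed step commutes with $X_\flat$. Hence $(\cM\Pi)_*\tilde X-\tilde X$ is a sum of generators, one for each step, with disjoint supports in $x_4$.

For (M) and (S) the generator is a shear field of order $3$ in the phases $\sigma$. In case (S) these phases come from removing the masks of the other registers. In both cases the generator does not involve the mask on the opposite side of the register being moved.

For (C) the generator is not changed by $\cM$. It contains no hidden phase, and it is the divergence of a bivector of order at least $5$ supported where the step takes place.

Put $\epsilon=a^{-5}$. A \emph{basic move} of $Z$ multiplies one factor of $Z$ on the right by $\exp(\epsilon ke)$. Here $e$ is a basis vector, and $k$ is one of the four real coordinates of a relay of $Z$ other than that factor. Basic moves of $C$ are defined in the same way. They commute with $X_1$.

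For each basic move $J$, the map $DJD^{-1}$ is a product of completed steps. For most factors it is $J$ itself, a single step. For $x_1$, a step (C) is followed by a left shear which restores $y_p$. For $x_4$, the move is followed by Hopf rotations of $x_6,\dots,x_9$ and of the $y_i$. Their angles are proportional to the change in $\psi_\bullet(x_4)$, which is $X_\flat$-invariant in the window, so these too are steps (C) and (S).

We now fix disjoint windows with the following programs.
\begin{itemize}
\item One program passes to the state with left masks only, and $\chi_R$ is supported in its core. The densities $\chi_L,\chi_Y$ are supported outside all programs. Thus $\cM$ commutes with $\tilde X$ on these three supports.
\item For each relay and each side, one program ends with only the masks of the opposite side on.
\item For each half and each word $\mathbf J$ in at most two of its basic moves, one program performs $D\mathbf JD^{-1}$ and then returns the masks to the default state.
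\end{itemize}
Later we shall subdivide the cores of the last windows, and add in each subwindow at most one step (S), on a relay.

\subsection{Ramps}\label{ramps}
Let $A$ be a relay. Let $O$ be a window in which no step is in progress, $\tilde X=X_\flat$, and only the right masks are on. We show how to produce an arbitrary small left shear field of $A$ in $O$. The other side is symmetric.

Let $\xi=(\xi_1,\dots,\xi_N)$ list the real coordinates of the following objects:
\begin{itemize}
\item the Hopf projections of $x_1,x_2,x_3$;
\item all the other factors except $A$;
\item the quaternions $\rho(2|\zeta_k(x_i)|\cdot 2)\,e^{-\qi\theta_{i,k}}x_{i-1}$, for $2\le i\le p$ and $k=1,2$.
\end{itemize}
The cutoff in the last line equals $1$ for $|\zeta_k|\ge1/8$. These functions are invariant under $T_1,T_2,T_3$.

Conversely, every invariant $g\in\cS_r$ independent of $A$ has the form $\mathsf G(\xi)$, with $\mathsf G$ of order $r$ and supported in a fixed ball. To see this, localize so that each $|\zeta_k(x_i)|$ is either greater than $1/8$ or less than $1/4$, and discard $\theta_{i,k}$ in the second case. The corresponding components of $\xi$ then embed the quotient of the remaining variables by $T_1,T_2,T_3$. We keep $x_4$ as a parameter in $\mathsf G$, so that supports in $x_4$ are preserved.

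Take two disjoint families of flow boxes for $x_3$, each forming a window. Let $d$ be the time coordinate in these boxes. There are fixed functions $\chi_1,\chi_2$, supported in the two families, such that $\chi_\nu F(d)$ has Hopf mean $\int F$ for every $F$ supported in $(0,1/2)$. Let $e(x_3)$ equal $e_\nu$ near the support of $\chi_\nu$, and be cut off so that its direction is locally constant. The \emph{ramp} is the left shear of $A$
\[
K=\exp\big(\tfrac12\beta(x_4)(s\cdot\xi)\,e(x_3)\big),\qquad s_l=b^{d}\sin\lambda_l ,
\]
where $\beta$ is a slow cutoff supported in $O$.

The ramp has scale $b$ in the hidden phases. Its generator, pushed forward by $\cM$, satisfies the hypotheses of Lemma \ref{circuit}, since $b^{3N+2}\omega_3\le a^{-3/2}$. Let $\Gamma$ and $P^\sharp$ be given by that lemma.

\begin{lemma}\label{channel}
Let $Q$ be a left shear field of $A$ with coefficients in $\cS_r$, $r\ge9$. Assume that it is supported over a closed set $S$ of values of $x_4$, near which $\beta=1$. Then there are left shear fields $h$ and $w$ of $A$, supported over $S$, such that in $O$
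\[
(\Gamma\cM Ke^w)_*(X_\flat+Q)\equiv X_\flat+P^\sharp+h .
\]
The \emph{input} $h$ has order $r$ and contains no hidden phase, and $w$ has coefficients in $\cS_{r-3}$. If $Q$ is changed by a term of order $s\ge r$, they can be corrected by terms of orders $s$ and $s-3$.
\end{lemma}

\begin{proof}
We take $h$ depending on $x_2,x_3,x_4$ and supported in $\{x_2\in O_2\}$. There, by Lemma \ref{circuit}(c), $\Gamma\cM K=\cM\tilde K$, where $\tilde K$ is $K$ evaluated a time $\psi$ further along the flow. Right masks commute with left fields, so
\[
(\Gamma\cM K)^*h=\Ad(\tilde K^{-1})h .
\]
We call these fields admissible when they lie in our class and have the order of $h$. It remains to check $(*)$ with $c=0$.

Write $\Delta=\Delta_1+\Delta_2$ with $\Delta_\nu\in e_\nu^\perp\simeq\C$, and treat each term in its own family of boxes. We have
\[
\Delta_\nu=\mathsf G(\xi)=\int\hat{\mathsf G}(s)e^{-is\cdot\xi}\,ds,
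\]
and $\Ad K^{-1}$ is multiplication by $e^{-is\cdot\xi}$. Fix a small $\eta>0$ and put $R=b^d$, so that $\lambda_l=R^{3l}$. Take
\[
h=\chi_0(x_2)\,\chi_\nu(x_3)\,\delta(d)\,\hat{\mathsf G}(s)\prod_{l=1}^N2\pi R\cos\lambda_l\;\kappa(\lambda_l).
\]
Here $\chi_0$ is a density in $O_2$. The function $\delta$ is a bump of integral $1$, supported in $[\eta,\eta+1/\log b]$. The cutoff $\kappa$ is periodic, equals $1$ near $0$, and is supported in $(-\pi/2,\pi/2)$ modulo $2\pi$.

The mean of $e^{-is\cdot\xi}h$ is an integral over $d$ of a function of $d$ and $\lambda(d)$. Expand this function in Fourier series in $\lambda$.
\begin{itemize}
\item By the substitution $s_l=R\sin\lambda_l$, the constant term is $\mathsf G(\xi)$, up to the negligible tail of $\hat{\mathsf G}$ at distance comparable to $R$.
\item Each derivative in $d$ or $\lambda$ costs $R^{1+o(1)}$, so the harmonics with $|m|>R^2$ are negligible.
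\item For $0<|m|\le R^2$, the top nonzero term of $m\cdot\lambda(d)$ dominates, and the derivative of this phase is at least a constant times $R^3$. Integration by parts shows that these terms are negligible.
\end{itemize}
So the mean is $\equiv\Delta_\nu$.

On the support of $h$, the $C^j$ norms of the $\lambda_l$ and of $e^{-is\cdot\xi}$ in the variables $(x_3,\xi)$ are at most $b^{C_j\eta}$. Let $\eta\to0$ slowly. Then $h$ and $\Ad(K^{-1})h$ have the order of $\Delta$, and the $\lambda_l$ are no longer needed as hidden phases. Replacing $K$ by $\tilde K$ makes an error one order higher, because $\psi\omega_3=O(1/a)$. This proves $(*)$, and Lemma \ref{averaging} applies.
\end{proof}

The point of this lemma is that $K$, $\Gamma$ and $P^\sharp$ do not depend on $Q$. Only the small term $h$ does.

\subsection{The fields $X^{(n)}$}
From now on $K$ and $e^{w_1}$ denote the products of all the ramps and of all the maps $e^w$ of Lemma \ref{channel} that we use. Let $h$ be the sum of all the inputs. Apply Lemma \ref{circuit} to the generators of all steps (M) and (S) and of all ramps, and let $\Gamma$ be the product of the resulting shears. Let $P^\sharp$ be the sum of the resulting fields and of the generators of the steps (C). Define
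\[
X^{(n)}=(D_c^{-1})_*(\tilde X+P^\sharp+h).
\]
If $Q$ is the sum of the shear fields produced by Lemma \ref{channel}, then
\begin{equation}\label{outer}
(D_c^{-1}\Gamma\cM Ke^{w_1}\Pi D)_*\big(X_1+(\Pi D)^*Q\big)\equiv X^{(n)} .
\end{equation}

The field $X^{(n)}-X_0$ is a sum of ten slow pieces, supported over disjoint closed sets of values of $x_4$:
\begin{itemize}
\item for each relay and each side, a shear field;
\item the shear fields of the $y_i$, including $\chi_YY$;
\item the generators of the steps (C).
\end{itemize}
The last two pieces have order $1/2$, by Lemma \ref{circuit}(a). They are already completely determined, because everything we shall add acts on relays.

Apply this at level $n+1$ and pull back by $\cR$. By \eqref{X1},
\[
X_0+V=X_1+V_Z+V_C+\sum V_\alpha ,
\]
where $\alpha$ ranges over the pairs (relay, side). The ten terms are supported over disjoint closed sets of values of $y_4$. Each $V_\alpha$ is a shear field with coefficients in $\cS_{p-1}$.

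The shears of the $y_i$ give $V_Z\in\cV^Z$. The steps (C) give $V_C\in\cV^C$; this is why we kept $x_1y_p$ fixed when moving $x_1$. Both terms have order at least $50$, because $(a')^{-1/2}\le a^{-50p}$ and passing to the coordinates of level $n$ loses at most $a^{2p}$. In particular $V/\omega_p$ has scale $a$.

Fields with disjoint supports commute. So it suffices to apply Lemma \ref{averaging}, with $X_*=X_1$, to each of the ten terms in its own class, with its own support condition in $y_4$. The admissible fields are those of the form $(\Pi D)^*Q$, up to a negligible term.

\begin{lemma}\label{generation}
Property $(*)$ holds in $\cV^Z$ and in $\cV^C$ with $c=17$. It requires only $a^{o(1)}$ unused subwindows in the core of each word of basic moves.
\end{lemma}

\begin{proof}
Let $u,u'$ be the two relays of the half under consideration. Call a bivector \emph{mixed} if it has one leg on $u$ and the other on $u'$. Write the basic moves as $\exp(\epsilon A)$.

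Let $A=k(u')W$, let $W_2$ be a right field on $u'$, and let $W,W_1$ be right fields on other factors of the same half. Then
\[
L_A(gW_1\wedge W_2)=\big((Ag)W_1+gk[W,W_1]\big)\wedge W_2-g\,(W_2k)\,W_1\wedge W .
\]
Summed over the four coordinates $k$, the squares $(W_2k)^2$ give a positive constant. Hence every multiple of $W_1\wedge W$ is a sum of such Lie derivatives, modulo multiples of fields $W_1'\wedge W_2$ with $W_1'$ on the same factor as $W_1$.

Take first $W_1$ on $u$, and argue symmetrically with $u,u'$ exchanged. This gives all bivectors with a leg on a relay. Take next $W_1$ on any other factor. This gives all the rest. Thus a bivector $\beta$ of order $s$, invariant under $T_1,\dots,T_4$, can be written as
\begin{equation}\label{lie}
\beta=\beta_0+\sum L_A\beta_A+\sum L_{A'}L_A\beta_{A'A},
\end{equation}
where $\beta_0$, $\beta_A$, $\beta_{A'A}$ are mixed, invariant, and of order $s-2$.

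Expand their coefficients in eigenfunctions of the Laplacian on $u$, and truncate. Each mixed bivector becomes a sum of $a^{o(1)}$ terms $\alpha(u)g\,W\wedge W'$. Here $\alpha$ is slow, $g$ is independent of $u$, and $W,W'$ are left fields on $u,u'$. The divergence of such a term is $\pm[\alpha W',gW]$, where $gW$ is a shear field of $u$. The map $\exp(\epsilon\alpha W')$ is a step (S).

Now replace each Lie derivative, along $A$, $A'$ or $\alpha W'$, by the difference quotient $(J^*-1)/\epsilon$ of the corresponding map $J$. The Lie series shows that the error has order $s+1$. Indeed each further term gains the factor $\epsilon=a^{-5}$, while each derivative costs at most $a$.

On expanding the products we obtain a sum of fields
\[
\mathbf J^*J_\alpha^*(\tilde gW).
\]
Here $\mathbf J$ is a word in at most two basic moves, $J_\alpha$ is $\exp(\epsilon\alpha W')$ or the identity, and $\tilde g$ is invariant and of order $s-17$.

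For each such term take an unused subwindow in the core of the window of $\mathbf J$. Add the step $J_\alpha$ there. In the new core put a ramp on $u$ and a density $\chi$, and let $Q=D_*(\chi\tilde gW)$. On that core $\Pi D=DJ_\alpha\mathbf J$, so
\[
(\Pi D)^*Q=\mathbf J^*J_\alpha^*(\chi\tilde gW).
\]
The mean of this field is the required term, because $\mathbf J$ and $J_\alpha$ commute with the $T_i$. Its Lie series lies in the class and has the prescribed support in $y_4$.
\end{proof}

Apply Lemma \ref{averaging} to $V_Z$ and $V_C$, at all levels. This is possible because $50\ge2\cdot17+9$. Give the successive corrections disjoint windows inside each core. By the diagonal argument, the total number of subwindows is $a^{o(1)}$ and all the added steps are slow. The resulting fields $Q$ have order at least $33$, and Lemma \ref{channel} gives their inputs.

Put also one ramp in the core of the window assigned to each pair $\alpha$ of a relay and a side. At this point $\Pi$, $\cM$, $K$, $\Gamma$ and $P^\sharp$ are fixed at all levels. Only the inputs $h_\alpha$ in these last eight windows remain to be chosen.

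In these windows $\Pi$ is the identity. So $(*)$ holds for the class of $V_\alpha$ with $c=0$, on taking $Q=D_*(\chi\Delta)$ for a density $\chi$. Since $p-1\ge9$, Lemmas \ref{averaging} and \ref{channel} give inputs $h_\alpha$ of order $p-1$ which realize the $V_\alpha$.

The $V_\alpha$, however, depend on the inputs $h'_\alpha$ of the next level. We therefore start from zero inputs and iterate, at all levels at once. A change of order $s$ in the $h_\alpha'$ is a change of order $100ps+p-1$ in the $V_\alpha$. By the last assertions of the two lemmas, it is met by a change of that order in the $h_\alpha$. The corrections have orders tending to infinity, so their asymptotic sums solve all the equations up to negligible terms.

Let $w_2$ be the sum of the ten fields $w$ obtained from Lemma \ref{averaging} with $X_*=X_1$. Then
\[
e^{w_2}_*(X_0+V)\equiv X_1+(\Pi D)^*Q .
\]
By \eqref{outer}, property (1) of Proposition \ref{prop} holds for
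\[
H=D_c^{-1}\circ\Gamma\circ\cM\circ K\circ e^{w_1}\circ\Pi\circ D\circ e^{w_2}.
\]
Every factor preserves volume. The factors $\Gamma$ and $K$ have scale $a^2$, the factors $\cM$, $e^{w_1}$, $e^{w_2}$ have scale $a$, and the others have scale $1$. The same is true of their inverses. So $H^{\pm1}$ has scale $a^{10}$.

\section{The slow spectrum}\label{s6}

It remains to prove (2) and (3) in Proposition \ref{prop}. The hypotheses on $f$ are not affected by composition with $D_c^{-1}$, so we omit that factor. Write
\[
H=\Gamma\circ\cM\circ\mathcal N,\qquad \mathcal N=K\circ e^{w_1}\circ\Pi\circ D\circ e^{w_2}.
\]
The essential fact is that no factor of $\mathcal N$ involves the phases $\sigma$.

Call a function \emph{oscillating} if there are $I\in\{6,7,8,9\}$ and a real function $\vartheta$ of the clocks, of order $-1$ and independent of $x_I$, such that:
\begin{itemize}
\item the function has scale $b^2$ in the hidden phases, with $\vartheta$ counted as one more phase;
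\item before substitution, its mean over some block of five phases $\sigma_{I,k,l}$ is zero.
\end{itemize}

\begin{lemma}\label{osc}
A sum of $a^{o(1)}$ oscillating functions is fast.
\end{lemma}

\begin{proof}
The scale on $M$ is at most $b^2a^{1+o(1)}\le a^2$. Expand in the phases and truncate at frequency $b^3$. Each term is a function of scale $b^2$ on $M$ times a harmonic.

Let $n_i$ denote its frequencies for the Hopf flows on the $x_i$. Up to a negligible term, $n_i=O(ab^4)$ for all $i$, and
\[
n_I\in\mu+a\Z+O(b^3),\qquad \mu=\sum_{l=1}^Lm_lB^l,\quad |m_l|\le b^3 .
\]
The second relation holds because $\vartheta$ and the $\lambda_l$ do not depend on $x_I$.

The blocks used in the masks are disjoint, so each exponent $l$ occurs with only one value of $k$. By the condition on the mean, some $m_l$ is not zero. Hence $B/2\le|\mu|\le a^{1/2}$.

The weight is $v=\sum n_ia^{p-i}$, so
\[
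v/a^{p-I}\in\mu+a\Z+O(b^4).
\]
Since $B=b^6$, the distance from $v$ to $a^{p-I+1}\Z$ is at least $a^{p-I}\ge a^4$. Finally, $a^{p-I+1}\Z$ contains $a^{p-5}\Z$.
\end{proof}

\begin{lemma}\label{inner}
Let $F$ be oscillating, with scale $b$ in place of $b^2$. Then $F\circ\mathcal N$ is oscillating, up to a negligible term.
\end{lemma}

\begin{proof}
A shear does not move the clocks, so it changes no phase. Composing with it is a substitution, in one register, by a function independent of the $\sigma$'s. This preserves the condition on the mean. The ramp $K$ raises the scale to $b^2$, and the other shears are slow.

Every other factor of $\mathcal N$ is the time-one map of a field with coefficients in $\cS_2$. Expand the composition in its Lie series. A derivative along a right field costs at most $b^2a^{1+o(1)}$, so the orders of the terms tend to infinity. Such a derivative is a combination of derivatives on $M$ and in the phases, with coefficients independent of the $\sigma$'s. So every term satisfies the condition on the mean.
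\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}(2)]
Cut $f\circ\Gamma\circ\cM$ by a slow partition of unity in the clocks. We arrange that on each piece:
\begin{itemize}
\item at most one step or ramp is in progress;
\item $\Gamma$ has the form given in Lemma \ref{circuit}(b);
\item for each $6\le i\le9$, one of the two $|\zeta_k(x_i)|$ stays above $1/2$.
\end{itemize}
Every mask which is on then has a Haar distributed factor whose clock does not occur in $\vartheta$. By Lemmas \ref{osc} and \ref{inner}, it suffices to split each piece into finitely many parts, each with mean zero over the five phases of such a factor.

Suppose first that $\Gamma$ acts on a register $A$ whose mask on the opposite side is on. Write
\[
f=(f-\E_Af)+\E_Af .
\]
The phases of that mask occur neither in $\Gamma$ nor in any other mask. Averaging over the five chosen phases makes the coordinate $A$ Haar distributed, and leaves the other coordinates fixed. So the first term has mean zero.

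The second term is not affected by $\Gamma$, and it has mean zero over $C$. It is therefore a finite sum of functions, each independent of $A$ and with mean zero over one other register of $C$. That register has a mask on, which gives the required five phases. The same argument applies to $f$ itself where $\Gamma$ is trivial.

The only other case is a step (M) on $u_1$ or $u_2$ with the other mask off. There $\Gamma$ and the masks of these two relays depend neither on $C$ nor on the phases of the masks of $C$. After composition with them, $f$ still has mean zero over $C$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}(3)]
The flow of $X_0$ preserves each slice $Z\times\{pt\}$ and its volume. A fast function has no component of weight zero, so its mean over $Z$ is negligible. By (2) we may therefore replace $f$ by $\E_Cf$, and assume that $f$ is a function on $Z$.

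Choose a cutoff $\varrho(x_4)$ equal to $1$ near the supports of all ramps on $u_1$ and $u_2$. We take it supported where no step (M) is in progress and both of these relays have a mask on. Write $f=f_1+f_2$, with
\[
f_1=\varrho\cdot(f-\E_{u_1,u_2}f).
\]
The first case of the preceding proof applies to $f_1$, with the pair $u_1,u_2$ in place of $C$. So $f_1\circ H$ is fast. The function $f_2$ has mean zero, and it is independent of $u_1,u_2$ where $\varrho=1$.

Consider $g=f_2\circ\Gamma\cM Ke^{w_1}\Pi D$. In this composition, the only maps which move a factor of $Z$ in a way that depends on $C$ are the ramps on $u_1,u_2$, their circuits, and the corresponding parts of $e^{w_1}$. These move only $u_1$ and $u_2$, at points where $\varrho=1$, and they come after all the moves of the clocks. Hence $g$ is a function on $Z$ alone. It has mean zero, because all the maps preserve volume.

Finally, $w_2$ is a sum of fields supported over disjoint closed sets of values of $y_4$. Each of them is either tangent to $C$, or tangent to $Z$ and divergence-free on each slice. Fix a point $c\in C$. If its coordinate $y_4$ lies in the support of a field of the first kind, or in none of the supports, then $g\circ e^{w_2}=g$ on $Z\times\{c\}$. Otherwise $e^{w_2}$ is a volume-preserving diffeomorphism of that slice. In both cases $g\circ e^{w_2}$ has mean zero over the slice.
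\end{proof}

This completes the proof of Proposition \ref{prop}, and hence of Theorem \ref{main}.

\section{Some open questions}

The argument works for every $p\ge13$, and we have made no attempt to lower the dimension. It depends on the existence of two commuting transitive actions on each register.

\begin{problem}
Which closed simply connected manifolds carry a (CF) vector field or diffeomorphism? Does any sphere carry one?
\end{problem}

The construction uses cutoff functions throughout, and it controls the spectral measures only near $2\pi\Z$.

\begin{problem}
Is there a real-analytic vector field on a simply connected manifold which is (CF) in the $C^\infty$ sense? Can a (CF) flow be mixing?
\end{problem}

\end{document}
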